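\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\G{{\mathbf G}}
\def\bt{{\mathbf t}}
\def\la{\lambda}
\def\ga{\gamma}
\def\ep{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Entropy production without the chaotic hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that on any closed Riemannian manifold, and for almost every external field of class $C^r$, $2\le r<\infty$, every SRB measure of the Gaussian thermostat has positive entropy production unless all its Lyapunov exponents vanish. There is no assumption of hyperbolicity, domination, curvature or closeness to equilibrium, and any number of zero exponents is allowed. In particular, a typical thermostat has no absolutely continuous invariant measure of positive entropy. The same results hold for almost every nonsingular flow of class $C^r$, $3\le r<\infty$.
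\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $n\ge2$ and let $E$ be a vector field on $M$. The {\it Gaussian thermostat} with external field $E$ is the flow $\phi$ on the unit sphere bundle $SM$ given by
\[\frac{D\dot\ga}{dt}=E-\langle E,\dot\ga\rangle\,\dot\ga .\]
Write $\G_E$ for its generator and put $\theta(x,v)=\langle E(x),v\rangle$. The divergence of $\G_E$ with respect to the Liouville volume $\Theta$ is $-(n-1)\theta$.

As in \cite{DP}, an {\it SRB measure} is an ergodic invariant probability measure $\mu$ whose entropy equals the sum of its positive Lyapunov exponents. Its {\it entropy production} is
\[e(\mu):=-\int\Div\G_E\,d\mu=-\sum\text{Lyapunov exponents}.\]
D. Ruelle \cite{Ru} proved that $e(\mu)\ge0$. A steady state driven by a nonconservative force should dissipate, so one expects strict inequality. Ruelle obtained it when $\mu$ has no vanishing exponents and is already known to be singular.

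For thermostats, strict positivity has been studied under the {\it chaotic hypothesis} of G. Gallavotti and E.G.D. Cohen \cite{GC}, that is, for uniformly hyperbolic flows. Fields with local potentials were treated in \cite{BGM,W}. N.S. Dairbekov and G.P. Paternain showed that an Anosov thermostat on a surface has $e=0$ only when $E$ is a gradient \cite{DP1}. In \cite{DP} they reached the same conclusion in any dimension, either near equilibrium or under a negative curvature condition. Realistic systems of interacting particles are not expected to be uniformly hyperbolic. Our aim is to show that, for typical fields, dissipation does not depend on this hypothesis.

We first say what typical means. Fix integers $r\ge2$ and $R>r+n+1$. Let $(e_i)$ be an orthonormal basis of the Sobolev space $H^R$ of vector fields, and let $(g_i)$ be independent standard normal variables. The series $\omega=\sum g_ie_i$ converges almost surely in $C^r$. A property holds for {\it almost every} $C^r$ field if, for each $E_0\in C^r$, it holds almost surely for $E_0+\omega$. This is a form of prevalence \cite{HSY}, and it implies density in $C^r$.

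\medskip

\noindent{\bf Theorem A.} {\it Let $M$ be any closed Riemannian manifold of dimension $n\ge2$, and let $2\le r<\infty$. For almost every $C^r$ external field, every SRB measure of the Gaussian thermostat which has a nonzero Lyapunov exponent has positive entropy production.}

\medskip

Thus, for such a field, $e(\mu)=0$ if and only if all the exponents of $\mu$ vanish. The metric is arbitrary and is not perturbed. For instance, $M$ may be a flat torus and $E_0$ the force in a system of any number of particles with a smooth interaction.

The theorem also shows that {\it for almost every field there is no absolutely continuous invariant probability measure of positive entropy}. Indeed, such a measure satisfies Pesin's formula in both directions of time. By Ruelle's inequality so do almost all its ergodic components, which are therefore SRB measures with $e=0$.

The proof applies as well to general flows, where $e(\mu)$ is again minus the sum of the exponents.

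\medskip

\noindent{\bf Theorem B.} {\it Let $3\le r<\infty$. For almost every $C^r$ vector field on a closed manifold the following holds. If the field has no zeros, then every SRB measure with a nonzero Lyapunov exponent has positive entropy production, and every absolutely continuous invariant probability measure has zero entropy.}

\medskip

The generic absence of absolutely continuous invariant measures is due to A.N. Liv\v sic and Ya.G. Sinai \cite{LS} for Anosov systems, and to A. Avila and J. Bochi \cite{AB} for arbitrary maps in the $C^1$ topology. The latter authors raise the question of higher regularity. For typical systems in our sense one cannot exclude measures of zero entropy, because of KAM theory on tori.

We now describe the proof. In the Anosov case, $e=0$ produces a smooth solution of $\G_E(u)=\theta$, which can be tested on closed orbits or in a Pestov identity. In the presence of zero exponents we have neither a smooth solution nor closed orbits. Instead we add the variable $l=\int\theta\,dt$ to the phase space and run a random walk which moves alternately along unstable and stable manifolds. If $e(\mu)=0$, each move has a density on its leaf. We prove that for almost every field the position after a fixed number of moves has a density in the whole extended phase space. Then $\mu$ is absolutely continuous. But in that case $l$ is a function of the other variables along the walk, which is a contradiction.

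The main difficulty is to bound the density without structural stability. An orbit segment of length $N$ survives only perturbations which are exponentially small in $N$, and even a constant loss at each scale would destroy the bound. We therefore isolate an exponentially small Gaussian part of the field. We carry the whole walk to the field with this part removed, and then carry it back, losing only a factor $1+O(N^{-2})$. In between, the endpoint depends linearly on the Gaussian part, which smooths its distribution over one range of scales.

Paths made of stable and unstable legs were introduced in the study of cohomological equations by A. Katok and A. Kononenko \cite{KK}. Obtaining densities by averaging over parameters is the transversality method, see \cite{PS,T}. Splitting off a small Gaussian part is a device from stochastic analysis \cite{FP}. The boxes in Section \ref{sproof} play the role of the juliennes in \cite{BW}. Basic Pesin theory is used as in \cite{BP}.

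\section{Finite orbit segments}

\subsection{The extended flow}
Let $\T=\re/\Z$ and $X=SM\times\T$, with a product metric and projection $\pi:X\to M$. To a $C^2$ section $q=(E,\psi)$ of $TM\oplus\re$ we associate the vector field
\[Z_q=e^{\psi}(\G_E+\theta\,\partial_l)\]
on $X$. The time change $e^\psi$ is auxiliary; it lets us perturb in the flow direction. Let $\Phi_t$ be the flow of $Z_q$ and put $f=f_q=\Phi_1$. Together with the translations of $\T$, the flow defines an action $\Phi_\bt$, $\bt\in\re^2$. The flip $\sigma(x,v,l)=(x,-v,l)$ satisfies $\sigma\Phi_t=\Phi_{-t}\sigma$.

We identify nearby tangent spaces by parallel transport. Closeness of maps is meant in $C^1$. If $x$ is iterated by $f$ and $x'$ by $f'$, we write
\[d_N(x,x')=\max_{|t|\le N}d(f^tx,f'^tx').\]

Constants are fixed in the following order, each from a countable set.
\begin{enumerate}
\item A bound $B$ for $\|q\|_{C^2}$, a number $\chi\in(0,1)$, and positive integers $d_s,d_c,d_u$ with sum $\dim X$. Put $\alpha=\chi/(800(R+1))$.
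\item A large even integer $k$, specified in Section \ref{sdens}.
\item A number $\ep>0$, sufficiently small in terms of the preceding ones.
\item Arbitrary positive integers $K$ and $N_0$.
\end{enumerate}
The bound $B$ determines $L\ge\|Df^{\pm1}\|$. It also determines $\tau\in(0,1/4)$ such that $\bt\mapsto\Phi_\bt x$ and $t\mapsto\pi\Phi_tx$ are uniformly bi-Lipschitz for $|\bt|,|t|\le2\tau$.

The letter $C$ denotes constants independent of $\ep$, $K$ and $N$, while $C_K$ may depend on $\ep$ and $K$. We write
\[a\lesssim b\quad\text{or}\quad a=O_*(b)\qquad\text{if}\qquad |a|\le C_Ke^{C\ep N}b.\]
Only finitely many such $C$ occur, and $\ep$ is chosen so that $C\ep<\alpha/100$ for all of them. The integer $N\ge N_0$ is always large, and
\[\zeta=e^{-\chi N/100},\qquad w=\zeta^{12}.\]

\subsection{Regular points}
Give $\re^{d_s}\times\re^{d_c}\times\re^{d_u}$ the maximum of the three Euclidean norms. Let $1\le\beta\le2$. A point $x$ is {\it $(N,\beta)$-regular} for $f$ if there are isomorphisms $I_t$ from this space onto $T_{f^tx}X$, $|t|\le N$, and block diagonal maps $\Delta_t=(\Delta^s_t,\Delta^c_t,\Delta^u_t)$ such that
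\begin{gather}
\|I_t\|\le1,\qquad \|I_t^{-1}\|\le Ke^{\ep|t|},\qquad \|I_{t+1}^{-1}\,Df\,I_t-\Delta_t\|\le\beta\ep,\label{reg}\\
\|\Delta_t^s\|,\ \|(\Delta^u_t)^{-1}\|\le e^{-4\chi},\qquad\|(\Delta^c_t)^{\pm1}\|\le e^{\ep},\qquad \|\Delta_t^{\pm1}\|\le3L.\notag
\end{gather}
We call the $I_t$ {\it frames}. The {\it charts} of $x$ are the maps $\exp\circ I_t$ on the balls of radius $r_1e^{-\ep|t|}$. Here $r_1=\ep/(CK)$ is so small that in the charts the derivative of $f$ stays within $3\ep$ of $\Delta_t$. Put $r_0=r_1/(100K)$.

We recall a standard fact. A sequence of linear maps $A_t$ with $\|A_t-\Delta_t\|\le3\ep$ has an invariant splitting $E^s_t\oplus E^c_t\oplus E^u_t$. Its projections $P^s_t,P^c_t,P^u_t$ are within $C\ep$ of the coordinate projections, and they are Lipschitz functions of $(A_t)$ in the supremum norm. (Extend the sequence to $t\in\Z$ by a fixed block diagonal map, and take the Riesz projections of the weighted shift on $\ell^\infty$ given by the circles $|z|=e^{\pm2\chi}$.) Hence $A_t|E^s$ and $A_t^{-1}|E^u$ have norm at most $e^{-3\chi}$, and $A_t^{\pm1}|E^c$ has norm at most $e^{C\ep}$.

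If $|e_{t+1}-A_te_t|\le\eta$ on $[t_0,t_2]$ and $t_0\le t_1\le t_2$, variation of constants gives
\begin{equation}\label{green}
\max_t|e_t|\lesssim\eta+|P^se_{t_0}|+|P^ce_{t_1}|+|P^ue_{t_2}|.
\end{equation}
The inhomogeneous term and these three components can be prescribed freely. In particular, frames determine a splitting of the tangent spaces along a regular orbit segment.

\begin{Lemma}\label{lreg}
Let $x$ be $(N,\beta)$-regular for $f$, and let $f'$ be $\eta$-close to $f$, with $\eta\le\zeta$.

{\rm(a)} If $d_N(x,x')\le\eta$, then $x'$ is $(N,\beta+N^{-2})$-regular for $f'$, with frames whose projections are $O_*(\eta)$-close to those of $x$ at all times.

{\rm(b)} There is $x'$ with $d_N(x,x')\lesssim\eta$. For $e_t=\exp_{f^tx}^{-1}f'^tx'$ we may prescribe $P^se_{-N}$, $P^ce_0$ and $P^ue_N$ to be any vectors of norm at most $\eta$. If $f'=f$, then $e_t$ is within $O_*(\eta^2)$ of the solution of the linearized equation with the same data.

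{\rm(c)} Let $x'$ be regular for $f'$, with any frames and with projections $P'$. If the two orbits are $\eta$-close on $[t-m,t]\subset[-N,N]$, then
\[\|P'^{\,b}_tP^a_t\|\lesssim\eta+e^{-\chi m}\]
whenever $b$ precedes $a$ in the list $s,c,u$. If they are $\eta$-close on $[t,t+m]\subset[-N,N]$, this holds whenever $b$ follows $a$. If both conditions hold, then $\|P'^{\,a}_t-P^a_t\|\lesssim\eta+e^{-\chi m}$.
\end{Lemma}

\begin{proof}
For (a), transport the frames in parallel. For (b), the equation to solve is $e_{t+1}=Df\,e_t+O(\eta+|e_t|^2)$, and the remainder has Lipschitz constant $O(\eta+|e_t|)$. By (\ref{green}) the contraction principle applies in a ball of radius $O_*(\eta)$. If $f'=f$, the remainder is quadratic.

For (c), let $v_t\in E^a_t$ be a unit vector and let $v_i$ be its backward iterates. Since $a\ne s$ we have $|v_i|\lesssim1$, so $Df'v_i-v_{i+1}=O_*(\eta)$. Since $b\neq u$, summation gives
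\[P'^{\,b}v_t=Df'^mP'^{\,b}v_{t-m}+O_*(\eta).\]
The first term is $O_*(e^{-\chi m})$, because $a=u$ or $b=s$. The second assertion follows by reversing time, and the third follows from the first two.
\end{proof}

\subsection{Plaques and steps}
Let $x$ be regular. An {\it unstable plaque} at $x$ is a disc $W\ni x$ with two properties. In the chart at time $0$ it is a $C^1$ graph over the ball of radius $r_1/2$ in $\re^{d_u}$. For $0\le t\le N$, the set $f^{-t}W$ lies in the chart at time $-t$ and is the graph of a $1$-Lipschitz map. Plaques exist by the graph transform. In the charts, each backward iterate contracts them by $e^{-3\chi}$. Their Riemannian volume is at most $1$.

An {\it unstable $(N,\beta)$-step} from $x$ is an $(N,\beta)$-regular point $y$ such that
\begin{equation}\label{step}
d(f^{-t}y,f^{-t}x)\le\beta r_0e^{-\chi t},\qquad 0\le t\le N.
\end{equation}
Put $J^u_T(y)=|\det Df^T|E^u_y|$. Stable plaques, stable steps and $J^s_T$ are defined in the same way with $f^{-1}$, and the next three lemmas also hold for them.

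\begin{Lemma}\label{lvol}
There is $C_1$ with the following property. Let $y$ be regular for $f$, let $f'$ be $\eta$-close to $f$, and let $W'$ be an unstable plaque for $f'$ at $x'$. Suppose that some $y''\in W'$ satisfies $d(y'',x')\le3r_0$ and $d(f'^{-t}y'',f^{-t}y)\le\eta$ for $0\le t\le N$. Let $0\le T\le N$, and let $a,b>0$ satisfy
\[e^{C_1\ep N}\eta\le a,\qquad e^{C_1\ep N}a\le b\le e^{-C_1\ep N}.\]
Put
\[V=\{z\in W':\ d(f'^tz,f^ty)\le b\text{ for }0\le t\le T,\ \ d(f'^Tz,f^Ty)\le a\}.\]
Up to factors $1\pm e^{-\ep N}$, the Jacobian of $f'^T|W'$ on $V$ equals $J^u_T(y)$, and
\[\vol V=c_ua^{d_u}/J^u_T(y),\]
where $c_u$ is the volume of the unit ball of $\re^{d_u}$. Orbits of points of $V$ stay $O_*(a)$-close to that of $y$ for $-N\le t\le T$.
\end{Lemma}

\begin{proof}
Work in the charts of $y$. Choose $b'\lesssim b$ such that every point within distance $b$ of $f^ty$ has $E^u_t$-coordinate smaller than $b'$.

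Points of $W'$ at distance $O_*(b)$ from $y''$ have backward orbits $O_*(b)$-close to that of $y$, and their tangent vectors contract backwards. By the computation in Lemma \ref{lreg}(c), their tangent spaces make an angle $O_*(b+e^{-\chi N})$ with $E^u_y$. So near $y$ the plaque is a graph over the $b'$-ball of $E^u_0$, with slope $O_*(b+e^{-\chi N})$ and with height $O_*(\eta)$ at the origin.

On balls of radius $2b'$, the map $f'$ differs from the linear part of $f$ by a map of size $O_*(\eta)$ at the origin and of Lipschitz constant $O_*(b)$. Each graph transform therefore contracts the slope and adds $O_*(b)$ to it. It multiplies the height by at most $e^{C\ep}$ and adds $O_*(\eta)$. Hence at each time $t\le T$ we obtain a graph over the $b'$-ball of $E^u_t$, with bounds of the same form.

The last graph contains $f'^TV$. Conversely, a point of that graph within $a$ of $f^Ty$ has a backward orbit $O_*(a)$-close to that of $f^Ty$. If $C_1$ is large, it therefore belongs to $f'^TV$. The bounds on slope and height now give
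\[\vol f'^TV=c_ua^{d_u}\bigl(1+O_*(b+e^{-\chi N}+\eta/a)\bigr).\]
The bounds on the slopes at times $0,\dots,T$ give the assertion on the Jacobian.
\end{proof}

The next lemma continues steps from one map to another with almost no loss of volume.

\begin{Lemma}\label{lcont}
Let $w\le\eta\le\zeta^{11}$. Let $f,f'$ be $\eta$-close, and let $x,x'$ be regular for them, with $d_N(x,x')\le\eta$. Let $W,W'$ be unstable plaques at $x,x'$. Denote by $S$ the set of unstable $(N,\beta)$-steps from $x$, and by $S'$ the set of unstable $(N,\beta+N^{-2})$-steps from $x'$.

For each $y\in S$ there is $y'\in S'$ with $d_N(y,y')\lesssim\eta$. Moreover, there is a function $Q\ge0$ on $(S\cap W)\times(S'\cap W')$, vanishing unless $d_N(y,y')\lesssim\eta$, such that
\[\int Q(y,y')\,dy'=1,\qquad\int Q(y,y')\,dy\le1+10e^{-\ep N}.\]
\end{Lemma}

\begin{proof}
Let $y\in S$. In the charts of $x'$, the backward orbit of $y$ is a pseudo-orbit of $f'$ with errors $O_*(\eta)$. Let $y''\in W'$ have the same $\re^{d_u}$-coordinate as $y$. By the mean value theorem, the difference $e_t$ of the two backward orbits satisfies $e_{t+1}=A_te_t+O_*(\eta)$ with $\|A_t-\Delta_t\|\le3\ep$. We have $|e_{-N}|\lesssim\eta$, so the stable and central components of $e_t$ are $O_*(\eta)$. Also $|P^ue_0|\le C\ep|e_0|$. Thus (\ref{green}) gives $|e_t|\lesssim\eta$ for $-N\le t\le0$.

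We can now apply Lemma \ref{lvol} with $T=N$ and with radii $a,b\lesssim\eta$ independent of $y$. It gives a nonempty set $V(y)\subset W'$ whose points $y'$ satisfy $d_N(y,y')\lesssim\eta$. They are regular by Lemma \ref{lreg}(a). They satisfy (\ref{step}) with $\beta+N^{-2}$: for $t\le C_K$ by closeness to $y$, and for larger $t$ because $W'$ contracts at the rate $e^{-3\chi}$. So $V(y)\subset S'$.

Put $Q(y,y')=1/\vol V(y)$ for $y'\in V(y)$, and $Q=0$ otherwise. The inequalities defining $V(y)$ are symmetric in $y$ and $y'$. Exchanging the two maps, we see that the set of $y\in W$ related to a given $y'$ has volume at most $(1+e^{-\ep N})c_ua^{d_u}/J^u_N(y')$. Finally, $J^u_N(y)$ and $J^u_N(y')$ both agree with the Jacobian of $f'^N|W'$ at $y'$ up to factors $1\pm e^{-\ep N}$. This gives the second integral.
\end{proof}

Let $\bar d$ be the distance between projections to $SM$, and put
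\[D_m(x,y)=\min\{\bar d(x,\sigma^i\Phi_ty):\ i=0,1,\ \ t\in\re,\ |t|\le m+1\}.\]
Let $D_m(x)$ be the same minimum for $y=x$, omitting the pairs with $i=0$ and $|t|<\tau$.

\begin{Lemma}\label{ltrans}
Let $A\ge1$ and $t=\lceil\chi^{-1}\log(C_2A)\rceil$, where $C_2$ is a large constant. If $d(f^{-t}y,f^{-t}y')\le Ae^{-\chi t}d(y,y')$, then
\[d(y,y')\le(CA)^C\,d(y',\Phi_\bt y)\qquad\text{for }|\bt|\le\tau.\]
Consequently, for every plaque $W$, every $x\in X$, $m\geq1$ and $\kappa>0$,
\begin{equation}\label{tube}
\vol\{y\in W:\ D_m(y,x)\le\kappa\}\le C_Km\kappa.
\end{equation}
\end{Lemma}

\begin{proof}
Put $D=d(y',\Phi_\bt y)$. Then $d(y,y')\le D+C|\bt|$, and
\[|\bt|\le C\,d(\Phi_\bt f^{-t}y,f^{-t}y)\le CL^tD+CAe^{-\chi t}d(y,y').\]
The last term can be absorbed, which proves the first claim. The set in (\ref{tube}) is covered by the $\kappa$-neighbourhoods of $Cm$ sets of the form $\{\Phi_\bt z:|\bt|\le\tau/2\}$. By the first claim, each of these meets $W$ in a set of diameter at most $C_K\kappa$.
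\end{proof}

\section{Walks along stable and unstable plaques}

\subsection{Paths and walks}
An {\it $(N,\beta)$-path} is a sequence $\ga=(x_0,\dots,x_k)$ in which $x_0$ is $(N,\beta)$-regular and $x_j$ is an $(N,\beta)$-step from $x_{j-1}$. The step is unstable for odd $j$ and stable for even $j$. A {\it completion} of $\ga$ consists of two further steps $x_{k+1},x_{k+2}$ such that
\begin{equation}\label{sep}
D_m(x_i,x_j)\ge e^{-\alpha m}/\beta,\qquad D_m(x_i)\ge e^{-\alpha m}/\beta
\end{equation}
for all $i\ne j$ in $\{0,\dots,k+2\}$ and all integers $N_0\le m\le N$. We call $z=x_{k+2}$ the {\it endpoint}.

A completion is almost determined by its endpoint. More precisely, for two completions of the same path and $w\le\rho\le\zeta$,
\begin{equation}\label{uniq}
d_N(z,\tilde z)\le\rho\quad\Longrightarrow\quad d_N(x_{k+1},\tilde x_{k+1})\lesssim\rho.
\end{equation}
Indeed, the orbits of $x_{k+1}$ and $\tilde x_{k+1}$ are within $4r_0e^{-\chi|t|}+\rho$ of each other. So they lie in the same charts and are $O_*(\rho)$-close at times $\pm N$, and (\ref{green}) applies.

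An {\it $(N,\beta)$-walk} from $x_0$ is a measure $\la$ on paths built from successive kernels. Given $x_0,\dots,x_{j-1}$, the kernel for $x_j$ is at most the volume on some plaque at $x_{j-1}$ of the appropriate type, restricted to the $(N,\beta)$-steps. The walk is {\it full} if equality always holds. Every kernel has mass at most $1$. Paths, completions and walks remain such when $N$ is decreased or $\beta$ is increased.

Frames and completions are defined by closed conditions in compact sets, and a plaque can be constructed from the frames. All choices below can therefore be made in a Borel way.

\begin{Lemma}\label{lcouple}
Let $f,f'$ be $O_*(w)$-close and let $d_N(x_0,x'_0)\lesssim w$. Let $\la$ be an $(N,\beta)$-walk for $f$ from $x_0$, and let $\la'$ be a full $(N,\beta+N^{-2})$-walk for $f'$ from $x_0'$. There is a measure on pairs $(\ga,\ga')$ with first marginal $\la$ and second marginal at most $(1+N^{-2})\la'$, carried by pairs with $d_N(x_j,x'_j)\lesssim w$ for all $j$. For such a pair, every completion of $\ga$ is $O_*(w)$-close in $d_N$ to a completion of $\ga'$.
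\end{Lemma}

\begin{proof}
Apply Lemma \ref{lcont} to the steps in turn, and multiply $\la\otimes\la'$ by $\prod_{j=1}^kQ_j(x_j,x'_j)$. The marginals are computed by integrating from the last step to the first. Two more applications of the lemma continue a completion. Condition (\ref{sep}) persists with $\beta+N^{-2}$, since $O_*(w)$ is much smaller than $N^{-2}e^{-\alpha N}$.
\end{proof}

\subsection{The response of the endpoint}
Put $\dot f_\omega=\frac{d}{ds}\big|_{s=0}f_{q+s\omega}$. It is linear in $\omega$, and $\dot f_\omega(x)$ depends only on the values of $\omega$ on $\pi\Phi_{[0,1]}x$.

\begin{Lemma}\label{llin}
To each completed path $\ga$ for $f=f_q$, with endpoint $z$, one can associate linear maps
\[U_\ga:T_{f^{-N}x_0}X\to E^c_z,\qquad A_\ga:C^0(TM\oplus\re)\to E^c_z\]
of norm $O_*(1)$ with the following properties.

{\rm(a)} Let $\|\omega\|_{C^2}\le B$ and $w\le\eta\le\zeta$. Let $\ga'$ be a completed path for $f'=f_{q+w\omega}$ with $d_N(x_j,x_j')\le\eta$ for all $j$. Then, with $v=\exp^{-1}_{f^{-N}x_0}f'^{-N}x_0'$,
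\[P^c_z\exp_z^{-1}z'=U_\ga v+wA_\ga\omega+O_*(\eta^2).\]

{\rm(b)} Let $j<k$ be odd and let $\xi\in(E^c_z)^*$. There is a covector $p$ at $fx_j$, with $|\xi|\lesssim|p|$, such that $\xi(A_\ga\omega)=p(\dot f_\omega(x_j))$ whenever $\dot f_\omega(f^tx_i)=0$ for all $(i,t)\ne(j,0)$ with $-N\le t<N$.
\end{Lemma}

\begin{proof}
In the situation of (a), the vectors $e_j(t)=\exp^{-1}_{f^tx_j}f'^tx'_j$ satisfy
\[e_j(t+1)=Df\,e_j(t)+w\dot f_\omega(f^tx_j)+O(\eta^2).\]
Let $t_j=-N$ for odd $j$ and $t_j=N$ for even $j$. By (\ref{step}), $e_j(t_j)=e_{j-1}(t_j)+O(e^{-\chi N})$.

Put $a_0(-N)=v$. For $j=1,\dots,k+2$ define $a_j(t)$, $|t|\le N$, by
\[a_j(t_j)=P^c_j\,a_{j-1}(t_j),\qquad a_j(t+1)=Df\,a_j(t)+w\,\Pi_j\dot f_\omega(f^tx_j).\]
Here the projections are those along the orbit of $x_j$, with $\Pi_j=P_j^c+P_j^s$ for odd $j$ and $\Pi_j=P_j^c+P_j^u$ for even $j$. The equation is solved forwards for odd $j$ and backwards for even $j$. Define the two maps by $P^ca_{k+2}(0)=U_\ga v+wA_\ga\omega$. They have norm $O_*(1)$.

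We claim that $\Pi_je_j(t)=a_j(t)+O_*(\eta^2)$ for $t=0$ and $t=-t_j$. Take $j$ even. By induction, $e_{j-1}(N)-a_{j-1}(N)$ is within $O_*(\eta^2)$ of $E^u_{j-1}$. The orbits of $x_{j-1}$ and $x_j$ are $e^{-\chi N/2}$-close on $[N/2,N]$. Lemma \ref{lreg}(c) gives $\|P^c_jP^u_{j-1}\|\lesssim e^{-\chi N/2}=\zeta^{50}$ at time $N$. Hence
\[P^c_je_j(N)=a_j(N)+O_*(\eta^2).\]
The component $P^u_je_j(N)$ has decayed to $O_*(e^{-\chi N})$ by time $0$, and the claim follows. The odd case is symmetric, and for $j=1$ it starts from $e_0(-N)=v$. This proves (a).

For (b), the hypothesis leaves the single inhomogeneous term $\dot f_\omega(x_j)$, and this defines $p$. If that term is central, then all the $a_i(t)$ are central. So it suffices to show that each map $P^c_i:E^c_{i-1}\to E^c_i$ at time $t_i$ has an inverse of norm $O_*(1)$. Take $i$ even. By Lemma \ref{lreg}(c), $P^s_iP^c_{i-1}$ and $P^c_{i-1}P^u_i$ are $O_*(\zeta^{50})$. Thus
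\[P^c_{i-1}P^c_iP^c_{i-1}=P^c_{i-1}+O_*(\zeta^{50}),\]
as required. The odd case is again symmetric.
\end{proof}

The field is a function of the position alone, so a perturbation acts on every orbit which passes over its support. The next lemma shows that it can nevertheless move one path and leave another fixed.

\begin{Lemma}\label{lcontrol}
Let $\kappa=e^{-\alpha N}$, and let $\ga,\ga'$ be completed paths for $f_q$. Suppose that for some odd $j<k$ we have $D_N(x_j,x_i')\ge\kappa/2$ for all $i$. Then for every $\xi\in(E^c_z)^*$ there is $\omega$ such that
\[\|\omega\|_{H^R}\le1,\qquad A_{\ga'}\omega=0,\qquad|\xi(A_\ga\omega)|\ge\zeta^{3/4}|\xi|.\]
\end{Lemma}

\begin{proof}
Let $p$ be given by Lemma \ref{llin}(b). Let $p(s)$ be its pull-back by the flow to $\Phi_sx_j$, and put $c(s)=\pi\Phi_sx_j$. Then
\begin{equation}\label{duh}
p(\dot f_\omega(x_j))=\int_0^1p(s)(\dot Z_\omega)\,ds=\int_0^1\langle o(s),\omega(c(s))\rangle\,ds,
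\end{equation}
where $\dot Z_\omega$ is the variation of $Z_q$, and $o(s)\in T_{c(s)}M\oplus\re$ represents the integrand. For $\omega=(E',\psi')$, the vector $\dot Z_\omega$ is the sum of $\psi'Z_q$, of $e^\psi\langle E',v\rangle\partial_l$, and of the vertical lift of $e^\psi(E'-\langle E',v\rangle v)$. These vectors fill the distribution $\mathcal D$ spanned by $Z_q$, $\partial_l$ and the vertical bundle of $SM$.

Since $\mathcal D+[Z_q,\mathcal D]=TX$, the function $o$ cannot vanish on an interval unless $p=0$. The fields $Z_q$ with $\|q\|_{C^2}\le B$ are precompact in $C^1$, so $\max_{[\tau/2,\tau]}|o|\ge|p|/C$. As $o$ is $C|p|$-Lipschitz, we have $|o|\ge|p|/C$ on a subinterval of $[\tau/2,\tau]$ of length $1/C$.

Consider the curves $\pi\Phi_tx_i$ and $\pi\Phi_tx'_i$ for $|t|\le N$, leaving out the part $|t|<2\tau$ of the curve of $x_j$. Call $s\in[\tau/2,\tau]$ {\it bad} if $c(s)$ is within $\kappa^4$ of a point $\pi\Phi_ty$ on one of these curves.

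At such a pair $(s,t)$ the two tangent lines make an angle at least $\kappa/C$. Otherwise $x_j$ would be at $\bar d$-distance less than $\kappa/2$ from $\Phi_{t-s}y$ or from $\sigma\Phi_{t+s}y$, contrary to (\ref{sep}) or to the hypothesis. Divide the set of pairs $(s,t)$ into $CN\kappa^{-2}$ squares whose side is a small multiple of $\kappa$. On a square which contains such a pair, the velocities vary by much less than this angle. So the values of $s$ in all such pairs in the square lie in an interval of length $C\kappa^3$. The bad times therefore have measure at most $CN\kappa$.

Choose $s$ which is not bad and satisfies $|o(s)|\ge|p|/C$. Let $\omega$ be a bump of height one in the direction of $o(s)$, supported in the ball of radius $\kappa^4/2$ about $c(s)$. Then $\|\omega\|_{H^R}\le C\kappa^{-4R}$ and $A_{\ga'}\omega=0$. The curve $c|[-2\tau,2\tau]$ meets the ball only at times within $C\kappa^4$ of $s$. Hence Lemma \ref{llin}(b) applies, and (\ref{duh}) is at least $\kappa^4|p|/C$. Since $\kappa^{4R+4}=\zeta^{1/2}$, it remains only to normalize $\omega$.
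\end{proof}

\section{A density bound for almost every field}\label{sdens}

Put
\[\beta_N=1+1/N,\qquad\rho_N=\zeta^{10},\qquad\delta_N=\zeta^{16}.\]
On a Euclidean space of dimension $d_c$, let $g_\delta(u)$ be the probability density proportional to $e^{-|u|/\delta}$. Its logarithm is $\delta^{-1}$-Lipschitz. Its Fourier transform is positive and has integral $C\delta^{-d_c}$.

Let $y$ be an $(N,\beta_N)$-regular point with given frames, and let $c\in E^c_y$. For an $(N,\beta_N)$-path $\ga$ define
\[F_N(\ga)=\sup_z\ g_{\delta_N}(P^c_y\exp_y^{-1}z-c).\]
The supremum is over the endpoints $z$ of completions of $\ga$ with $d_N(z,y)\le\rho_N$, and it is zero if there are none. Set
\[\mathcal M_N(q)=\sup\int F_N\,d\la,\]
where the supremum is over all $y$, frames and $c$, and all $(N,\beta_N)$-walks $\la$ for $f_q$ from any starting point. This number is finite for each $N$. It measures the density of the endpoint in the central directions at scale $\delta_N$.

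\begin{Proposition}\label{pmain}
Let $q_0\in C^2$, and let $\omega_1$ be the Gaussian section of $TM\oplus\re$ associated with $H^R$. Almost surely on the event $\|q_0\|_{C^2}+\|\omega_1\|_{C^2}\le B/3$, the sequence $\mathcal M_N(q_0+\omega_1)$ is bounded.
\end{Proposition}

\begin{proof}
Let $\omega_2$ be an independent copy of $\omega_1$. For each $N$ put
\[\omega=w\omega_1+\sqrt{1-w^2}\,\omega_2,\qquad q=q_0+\omega_1,\qquad q_*=q-w\omega.\]
Then $\omega$ has the same law as $\omega_1$, and it is independent of $q_*$. Write
\[f=f_q,\quad f_*=f_{q_*},\quad N'=\lceil9N/10\rceil,\quad\beta_*=\beta_N+N^{-2},\quad\rho_*=\zeta^{19/2}.\]
Note that $\rho_{N'}$ is comparable to $\zeta^9$, that $\delta_{N'}$ is comparable to $\zeta^{14.4}$, and that $\beta_*+N^{-2}\le\beta_{N'}$. We shall bound $\mathcal M_N$ in terms of $\mathcal M_{N'}$.

\medskip
{\it Step 1: linearized endpoints.} Fix $q_*$ with $\|q_*\|_{C^2}\le B$. Consider triples $(x_*,y_*,v)$ of the following kind. The points $x_*,y_*$ belong to a fixed $L^{-N}w$-net of $X$ and are $(N,\beta_*)$-regular for $f_*$. The vector $v$ belongs to a $\zeta^{20}$-net of the unit ball of $T_{f_*^{-N}x_*}X$. There are at most $e^{C_0N}$ triples, where $C_0$ does not depend on $k$, $\ep$ or $K$. We require
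\[\alpha k/8>C_0+d_c+1.\]

For each triple choose frames at $y_*$, with central projection $P_*$, and a full $(N,\beta_*)$-walk $\la_*$ for $f_*$ from $x_*$. Let $\Gamma$ be the set of paths which have a completion with $d_N(z,y_*)\le\rho_*$, and choose one such completion for each of them. None of these choices involves $\omega$. For $\ga\in\Gamma$ put
\[Y(\ga)=P_*\bigl(\exp_{y_*}^{-1}z+U_\ga v+wA_\ga\omega\bigr)\in E^c_{y_*},\]
and let $\nu$ be the image of $\la_*|\Gamma$ under $Y$. By Lemma \ref{lreg}(c), $P_*|E^c_z$ is $O_*(\rho_*)$-close to an isometry.

\medskip
{\it Step 2: smoothing.} Taking the expectation in $\omega$ gives
\[\mathbb E|\hat\nu(\xi)|^2\le\iint_{\Gamma\times\Gamma}\exp\Bigl(-\frac{w^2}2\bigl\|\xi P_*A_\ga-\xi P_*A_{\ga'}\bigr\|^2_{(H^R)^*}\Bigr)\,d\la_*(\ga)\,d\la_*(\ga').\]
Let $|\xi|\ge\zeta^{-13}$. If the pair $\ga,\ga'$ satisfies the hypothesis of Lemma \ref{lcontrol}, the integrand is at most $\exp(-\zeta^{-1/2}/8)$. If it does not, each of the $k/2$ odd vertices of $\ga$ lies in a set determined by $\ga'$. By (\ref{tube}), this set has volume at most $C_KNe^{-\alpha N}$ on every plaque. Therefore
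\[\mathbb E|\hat\nu(\xi)|^2\le\exp(-\zeta^{-1/2}/8)+(C_KNe^{-\alpha N})^{k/2}\le e^{-\alpha kN/4}.\]
By Markov's inequality and the choice of $k$, outside an event of probability $e^{-N}$ we have
\begin{equation}\label{high}
\int_{|\xi|\ge\zeta^{-13}}|\hat\nu|\,(\hat g_{\delta_N}+\hat g_{\delta_{N'}})\,d\xi\le\zeta\qquad\text{for all triples.}
\end{equation}

Let $\nu_0$ be the function whose Fourier transform is the restriction of $\hat\nu$ to $|\xi|<\zeta^{-13}$. Bernstein's inequality gives
\[\|\nu_0*g_{\delta_{N'}}-\nu_0\|_\infty\le C\delta_{N'}\zeta^{-13}\|\nu_0\|_\infty\le C\zeta^{1.4}\|\nu_0\|_\infty.\]
Also $\|\nu_0*g_{\delta_N}\|_\infty\le\|\nu_0\|_\infty$. So (\ref{high}) implies
\begin{equation}\label{smooth}
\|\nu*g_{\delta_N}\|_\infty\le(1+\zeta)\|\nu*g_{\delta_{N'}}\|_\infty+3\zeta.
\end{equation}

Restrict now to the event in the statement, intersected with $\{\|\omega_2\|_{C^2}\le B/3\}$. There $\|\omega\|_{C^2}\le B$ and $\|q_*\|_{C^2}\le B$. By the Borel--Cantelli lemma, almost surely (\ref{smooth}) holds for all large $N$ and all triples. Fix such a sample.

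\medskip
{\it Step 3: from $f$ to $f_*$.} Take data $x_0,\la,y,c$ as in the definition of $\mathcal M_N(q)$. The maps $f$ and $f_*$ are $Cw$-close. By Lemma \ref{lreg}(a),(b) there is a triple such that $d_N(x_0,x_*)\lesssim w$ and $d_N(y,y_*)\lesssim w$, and such that $v$ is within $\zeta^{20}$ of $\exp^{-1}_{f_*^{-N}x_*}f^{-N}x_0$. By Lemma \ref{lreg}(c) there is an isometry $\iota:E^c_y\to E^c_{y_*}$ with $\iota P^c_y=P_*+O_*(w)$. Put $c_*=P_*\exp^{-1}_{y_*}y$.

Let $\ga_*\in\Gamma$, with its chosen completion. Consider any completed path for $f$ from $x_0$ whose vertices are $O_*(\rho_*)$-close in $d_N$ to those of $\ga_*$, and let $z'$ be its endpoint. Lemma \ref{llin}(a) gives
\begin{equation}\label{key}
\iota P^c_y\exp_y^{-1}z'=Y(\ga_*)-c_*+O_*(\zeta^{19}).
\end{equation}
Here the changes of base point and of projection also contribute only $O_*(\rho_*^2)=O_*(\zeta^{19})$. The error is much smaller than $\zeta\delta_N$.

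Couple $\la$ with $\la_*$ by Lemma \ref{lcouple}, and let $(\ga,\ga_*)$ be a coupled pair. A completion of $\ga$ which ends within $\rho_N$ of $y$ continues to a completion of $\ga_*$ which ends within $\rho_*$ of $y_*$. Thus $\ga_*\in\Gamma$, and by (\ref{uniq}) this completion is $O_*(\rho_*)$-close to the chosen one. So (\ref{key}) applies and gives
\[F_N(\ga)\le(1+\zeta)\,1_\Gamma(\ga_*)\,g_{\delta_N}(Y(\ga_*)-c_*-\iota c).\]
Integrating, we obtain
\begin{equation}\label{there}
\int F_N\,d\la\le(1+2N^{-2})\|\nu*g_{\delta_N}\|_\infty.
\end{equation}

\medskip
{\it Step 4: back from $f_*$ to $f$.} Let $\la'$ be a full $(N,\beta_*+N^{-2})$-walk for $f$ from the same point $x_0$. It is also an $(N',\beta_{N'})$-walk. Couple $\la_*$ with $\la'$, and let $(\ga_*,\ga')$ be a coupled pair with $\ga_*\in\Gamma$. The chosen completion of $\ga_*$ continues to a completion of $\ga'$, which ends within $\rho_*+O_*(w)\le\rho_{N'}$ of $y$.

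Truncating the frames of $y$ to $|t|\le N'$ changes $P^c_y$ by $O_*(e^{-\chi N'})$, by Lemma \ref{lreg}(c). So (\ref{key}) holds for the truncated frames as well, with a slightly different isometry $\iota$. Given $u\in E^c_{y_*}$, form $F_{N'}$ with the data $y$ and $\iota^{-1}(u-c_*)$. Then
\[g_{\delta_{N'}}(Y(\ga_*)-u)\le(1+\zeta)F_{N'}(\ga').\]
Integrating and taking the supremum over $u$, we obtain
\begin{equation}\label{back}
\|\nu*g_{\delta_{N'}}\|_\infty\le(1+2N^{-2})\mathcal M_{N'}(q).
\end{equation}

Together, (\ref{smooth}), (\ref{there}) and (\ref{back}) give
\[\mathcal M_N(q)+1\le(1+5N^{-2})(\mathcal M_{N'}(q)+1)\]
for all large $N$. Since $N'<N$ and $\prod(1+5N^{-2})$ converges, the sequence is bounded. This conclusion concerns $\omega_1$ alone, and $\{\|\omega_2\|_{C^2}\le B/3\}$ has positive probability. Fubini's theorem completes the proof.
\end{proof}

\section{Positivity of entropy production}\label{sproof}

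\subsection{The walk of a measure with $e=0$}
There are countably many choices of the constants. By Proposition \ref{pmain} and Fubini's theorem, for almost every $E$ there is $\psi$ with the following property. For $q=(E,\psi)$, the sequence $\mathcal M_N(q)$ is bounded for all large $B$ and all admissible choices of the other constants. Fix such $q$ and $B$.

Suppose that the thermostat has an SRB measure $\mu$ with $e(\mu)=0$ and a nonzero exponent. Then $\mu$ has exponents of both signs, has positive entropy, and satisfies Pesin's formula in both directions of time. The measure $e^{-\psi}\mu$, normalized, is ergodic for $e^\psi\G_E$. Its entropy and exponents are those of $\mu$ multiplied by a common factor.

Let $\hat\mu$ be the product of this measure with Lebesgue measure on $\T$. It is $f$-invariant, and it has the same entropy and one more zero exponent. So Pesin's formula holds for $(f,\hat\mu)$ and for $(f^{-1},\hat\mu)$.

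By a theorem of F. Ledrappier and L.-S. Young \cite{LY}, an invariant measure of a $C^2$ diffeomorphism which satisfies Pesin's formula has absolutely continuous conditional measures on unstable manifolds. Zero exponents are allowed in this theorem. Hence there are measurable partitions $\xi^u,\xi^s$, subordinate to the unstable and stable manifolds, on whose elements $\hat\mu$ has absolutely continuous conditional measures.

Let $d_s,d_c,d_u$ be the numbers of negative, zero and positive exponents of $\hat\mu$. Choose $\chi$ so that the nonzero exponents have modulus at least $5\chi$, and then choose $k$ and $\ep$. Let $\Lambda$ be the set of points which have frames for all $t\in\Z$, with zero error in the last inequality of (\ref{reg}). By Pesin theory, $\hat\mu(\Lambda)>0$ for large $K$. The local stable and unstable manifolds of a point of $\Lambda$ are plaques for every $N$. They contain every point which is a step of the corresponding type for every $N$.

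Define a Markov chain $x_0,\dots,x_{k+2}$ as follows. The point $x_0$ has law $\hat\mu$. The point $x_j$ is drawn from the conditional measure on $\xi^u(x_{j-1})$ if $j$ is odd, and on $\xi^s(x_{j-1})$ if $j$ is even. Each $x_j$ has law $\hat\mu$, and each transition is reversible.

\begin{Lemma}\label{lsep}
Almost surely on the event that all $x_j$ lie in $\Lambda$, the inequalities (\ref{sep}) hold with $\beta=1$ for all large $m$.
\end{Lemma}

\begin{proof}
Put $\kappa=e^{-\alpha m}$. If $i\ne j$, the law of $x_i$ given $x_j$ is an average of absolutely continuous measures on leaves; for $i<j$ this uses reversibility. So the first inequality follows from (\ref{tube}) and the Borel--Cantelli lemma.

For the second, note that almost no point projects to a closed orbit in $SM$. Also, no orbit in $SM$ meets its own flip, since the flip would then fix the midpoint. So times in a bounded interval cause no difficulty. We treat large positive times using unstable manifolds; negative times are treated in the same way using stable manifolds.

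Let $W$ be the local unstable manifold of a point of $\Lambda$, and put $N=m+1$. Fix an integer $T$ with $T_0\le T\le N$, where $T_0$ is a large constant. Fix $i\in\{0,1\}$ and a square of diameter $\tau$ in $[-1,1]^2$. Let $\mathcal Y$ be the set of $x\in W\cap\Lambda$, within $r_0$ of the centre of $W$, such that
\[d(f^Tx,\Phi_\bt\sigma^ix)\le C\kappa\]
for some $\bt$ in the square. The points which violate the second inequality at a time $t\ge T_0$ are covered by $Cm$ such sets. So it suffices to show that $\vol\mathcal Y\le C\kappa^{1/4}$.

Suppose that the orbits of $x,x'\in\mathcal Y$ stay $2\kappa^{1/4}$-close on $[0,T]$. They lie on the graphs in the proof of Lemma \ref{lvol}, so
\[d(f^{T-t}x,f^{T-t}x')\le C_Ke^{\ep T-\chi t}d(f^Tx,f^Tx'),\qquad0\le t\le T.\]
Moreover, $f^Tx'$ is within $C(\kappa+d(x,x'))$ of $\Phi_\bt f^Tx$ for some $|\bt|\le\tau$. Lemma \ref{ltrans} gives
\[d(f^Tx,f^Tx')\le C_Ke^{C\ep T}\bigl(\kappa+e^{-\chi T}d(f^Tx,f^Tx')\bigr).\]
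If $T_0$ is large, the last term is absorbed, and $d(f^Tx,f^Tx')\le\kappa^{3/4}$.

Take a maximal subset of $\mathcal Y$ in which no two orbits stay $2\kappa^{1/4}$-close on $[0,T]$. About its points, the sets $V$ of Lemma \ref{lvol} with $(a,b)=(\kappa^{3/4},2\kappa^{1/4})$ cover $\mathcal Y$, while those with $(a,b)=(\kappa^{1/2},\kappa^{1/4})$ are disjoint. Comparing their volumes gives $\vol\mathcal Y\le2\kappa^{1/4}$.
\end{proof}

For almost every $x\in\Lambda$, the conditional measures at $x$ give positive mass to the intersection of $\Lambda$ with any neighbourhood of $x$ in its leaf. So with positive probability all the $x_j$ lie in $\Lambda$ and each is an $(N,1)$-step from its predecessor for every $N$. By Lemma \ref{lsep}, we can choose $N_0$ and a smaller event $\mathcal G$, still of positive probability, with two further properties. On $\mathcal G$ the inequalities (\ref{sep}) hold with $\beta=1$ for all $m\ge N_0$, and the densities of the transitions with respect to leaf volume are bounded by a constant. Let $\nu_{x_0}$ be the law of $x_{k+2}$ given $x_0$, restricted to $\mathcal G$.

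\begin{Lemma}\label{lac}
For almost every $x_0$, the measure $\nu_{x_0}$ is absolutely continuous with respect to the volume of $X$.
\end{Lemma}

\begin{proof}
For $y\in\Lambda$ and $i=1,3$, let $\mathcal B_i(y)$ be the set of $z$ such that
\[d_N(z,y)\le i\zeta^{11},\qquad d(f^{\pm N}z,f^{\pm N}y)\le iw,\qquad|P^c_y\exp_y^{-1}z|\le i\delta_N.\]
Put $v_N(y)=w^{d_s+d_u}\delta_N^{d_c}/(J^s_N(y)J^u_N(y))$. We claim that
\begin{equation}\label{boxes}
\vol\mathcal B_1(y)\ge v_N(y)/C',\qquad\nu_{x_0}(\mathcal B_3(y))\le C'v_N(y),
\end{equation}
where $C'$ denotes constants independent of $N$ and $y$.

For the first inequality, write $e_t=\exp^{-1}_{f^ty}f^tz$ and $\Psi(z)=(P^se_{-N},P^ce_0,P^ue_N)$. By Lemma \ref{lreg}(b), $\Psi(\mathcal B_1(y))$ contains the product of the balls of radii $w/2$, $\delta_N$ and $w/2$. By Lemma \ref{lreg}(a), each $z\in\mathcal B_1(y)$ has a splitting which is $O_*(\zeta^{11})$-close to that of $y$ at all times. On its three subspaces, $|D\Psi\,u|$ is at most $2|Df^{-N}u|$, $2|u|$ and $2|Df^Nu|$ respectively. The angles between the subspaces at time $0$ are bounded below, so $|\det D\Psi|\le C_KJ^s_N(y)J^u_N(y)$. The area formula gives the inequality.

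For the second, the law of $\ga=(x_0,\dots,x_k)$ on $\mathcal G$, given $x_0$, is at most a constant times an $(N,\beta_N)$-walk. If $\ga$ has a completion ending in $\mathcal B_3(y)$, then $F_N(\ga)\ge\delta_N^{-d_c}/C$ for the data $y$ and $c=0$. The walk gives mass at most $C\mathcal M_N(q)\delta_N^{d_c}$ to such paths.

Fix one of these paths, and consider its completions in $\mathcal G$ which end in $\mathcal B_3(y)$. By (\ref{uniq}), any two of the possible points $x_{k+1}$ are $\zeta^{10}$-close in $d_N$. They are also $7w$-close at time $N$. By Lemma \ref{lvol}, they fill a volume at most $Cw^{d_u}/J^u_N(x_{k+1})$ in the plaque at $x_k$. In the same way, given $x_{k+1}$, the possible endpoints $z$ fill a volume at most $Cw^{d_s}/J^s_N(z)$.

It remains to compare the Jacobians. By Lemma \ref{lreg}(c), $J^s_N(z)$ and $J^u_N(z)$ are comparable to $J^s_N(y)$ and $J^u_N(y)$. Apply the same lemma with $t$ in place of $N$, on the interval $[t/2,t]$. It shows that the unstable spaces at $f^tx_{k+1}$ and $f^tz$ are $C_Ke^{-\chi t/4}$-close. So $J^u_N(x_{k+1})$ is comparable to $J^u_N(z)$. Since $\mathcal M_N(q)$ is bounded, (\ref{boxes}) follows.

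Now let $\mathcal K\subset\Lambda$ be a compact set of zero volume. Choose a maximal family of disjoint sets $\mathcal B_1(y_i)$ with $y_i\in\mathcal K$. If $y\in\mathcal K$, then $\mathcal B_1(y)$ meets some $\mathcal B_1(y_i)$ in a point $z$. By Lemma \ref{lreg}(c),
\[P^c_{y_i}\exp^{-1}_{y_i}y=P^c_{y_i}\exp^{-1}_{y_i}z-P^c_y\exp_y^{-1}z+O_*(\zeta^{22}),\]
and hence $y\in\mathcal B_3(y_i)$. By (\ref{boxes}), $\nu_{x_0}(\mathcal K)$ is at most a constant times the volume of the $\zeta^{11}$-neighbourhood of $\mathcal K$. Letting $N\to\infty$ gives $\nu_{x_0}(\mathcal K)=0$. As $\nu_{x_0}$ is carried by $\Lambda$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem A}
We know that $e(\mu)\ge0$, so it suffices to derive a contradiction in the situation above.

The measure $\int\nu_{x_0}\,d\hat\mu(x_0)$ is nonzero, absolutely continuous, and bounded by $\hat\mu$. So $\mu$ has a nonzero absolutely continuous part. By ergodicity, $\mu=h\,\Theta$ for some measurable function $h$.

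The time-one map of $e^\psi\G_E$ preserves $he^{-\psi}\Theta$. Its Jacobian with respect to $e^{-\psi}\Theta$ is $\exp(-(n-1)\int_0^1e^\psi\theta\,dt)$, and the integral here is exactly the increment of $l$ under $f$. Therefore
\[\mathcal I=l-\frac{\log h}{n-1}\pmod1\]
is $f$-invariant $\hat\mu$-almost everywhere. By Hopf's argument, $\mathcal I$ is almost everywhere constant on almost every element of $\xi^s$ and of $\xi^u$. So $\mathcal I(x_{k+2})=\mathcal I(x_0)$ almost surely, and $\nu_{x_0}$ is carried by one level set of $\mathcal I$.

A level set meets each fibre of $X\to SM$ at most once, so it has zero volume. By Lemma \ref{lac}, $\nu_{x_0}=0$ for almost every $x_0$. This contradicts the fact that $\mathcal G$ has positive probability. \qed

\subsection{Proof of Theorem B}
Let $M$ now be the manifold which carries the flow; we may assume $\dim M\ge2$. For a $C^3$ vector field $q$ without zeros, put $X=M\times\T$ and $Z_q=q+(\Div q)\,\partial_l$. Let $B$ bound $\|q\|_{C^3}$ and $1/\min|q|$. Measure perturbations in $C^3$, and add the condition $1/\min|q|\le B/3$ to the event in Proposition \ref{pmain}. Let $\bar d$ be the distance in $M$, and omit the flip. The maps $A_\ga$ are now bounded on $C^1$, and the invariant function in the last step is $l+\log h$. The only proof which changes is that of Lemma \ref{lcontrol}.

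In that proof there are now no bad times, by (\ref{sep}) and the hypothesis. Write $p(s)=(p_M(s),p_l)$, where $p_l$ is constant. Formula (\ref{duh}) becomes
\[p(\dot f_\omega(x_j))=\int_0^1\bigl(p_M(s)(\omega)+p_l\Div\omega\bigr)\,ds.\]
Take $\omega(x)=\omega_0(x/\kappa^4)$ in normal coordinates at $c(\tau)$, with $\omega_0$ supported in the ball of radius $1/2$. Let $\ell$ be the tangent line of $c$ at time $\tau$, with the parametrization given by $\dot c(\tau)$. The integral equals
\[\kappa^4\int_\ell p_M(\tau)(\omega_0)+p_l\int_\ell\Div\omega_0+O(\kappa^8|p|+\kappa^4|p_l|).\]
The vector $\int_\ell\omega_0$ and the number $\int_\ell\Div\omega_0$ can be prescribed independently, because the latter involves derivatives transverse to $\ell$. So the integral can be made at least $\kappa^4|p|/C$, with $\|\omega\|_{H^R}\le C\kappa^{-4R}$, as before.

This proves the statement on SRB measures. The statement on absolutely continuous measures follows as in the introduction. \qed

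\section{Final remarks and open problems}

Without hyperbolicity, gradients are not the only fields whose thermostat preserves a smooth volume. On the $n$-torus take the metric $e^{2U}|dx|^2$, with $U$ arbitrary, and put
\[E=a\,\partial_1,\qquad a=-\frac{\partial_1U}{1+e^{2U}},\qquad u(x,v)=\langle\partial_1,v\rangle.\]
For unit vectors $v$ we have $\langle\nabla_v\partial_1,v\rangle=\partial_1U$. Hence
\[\G_E(u)=\partial_1U+a(e^{2U}-u^2)=-a(1+u^2),\qquad\G_E\log(1+u^2)=-2\theta.\]
So $(1+u^2)^{-(n-1)/2}\Theta$ is invariant, although $\theta=-\frac12\partial_1\log(1+e^{2U})\,dx^1$ is in general not closed. Thus the characterization of volume preserving thermostats in \cite{DP1,DP} does not extend to arbitrary flows.

Theorem A does not identify the exceptional fields. In particular it leaves open the following question from \cite{DP}.

\medskip
{\it If an Anosov Gaussian thermostat with $n\ge3$ has zero entropy production, must its field be a gradient?}
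\medskip

Our theorems apply to all SRB measures, but they do not assert that such measures exist. Finally, we needed $r<\infty$ in Lemma \ref{lcontrol}, where the norm of a small bump has to be polynomial in its radius.

\medskip
{\it Do Theorems A and B hold for almost every $C^\infty$, or real analytic, field?}

\end{document}
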